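\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\so}{\mathfrak{so}(n)}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[A local gauge for the Weyl tensor]{A local gauge for the Weyl tensor and finiteness in conformal geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if the Weyl tensor of an $n$-manifold, $n\ge4$, is small in $L^{n/2}$ on a ball, then on a ball of comparable size there are coordinates in which the conformal structure is uniformly close to the Euclidean one. The error is linear in the norm of the Weyl tensor, and the other hypotheses involve no derivatives of the metric. As an application, closed manifolds with lower bounds on Ricci curvature and volume, and upper bounds on diameter and Weyl energy, have finitely many diffeomorphism types. We also obtain a criterion for the local conformal flatness of bounded measurable metrics.
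\end{abstract}

\maketitle

\section{Introduction}

Harmonic coordinates have two main uses in Riemannian geometry. They turn curvature identities into elliptic equations, which gives regularity theorems. They can also be constructed on balls whose size is controlled by geometric data, which gives compactness and finiteness theorems \cite{A}, \cite{AC}.

Liimatainen and Salo \cite{LS} found a conformal counterpart of the first use: the Weyl tensor $W$ is elliptic in $n$-harmonic coordinates once the determinant of the metric is normalized. They suggested that other applications of harmonic coordinates could have conformal versions. They also asked, as did \cite[Section 2.7]{IM} and \cite{M}, how to recognize conformal flatness of very rough metrics. The obstacle in both cases is that the size of their coordinate neighborhoods depends on a H\"older norm of the metric. In this article we construct a gauge whose size and quality are controlled by the conformally invariant \emph{Weyl energy} $\int|W|^{n/2}\,dV$.

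Throughout, $n\ge4$, manifolds are connected, and metrics are smooth unless stated otherwise. We write $B_r$ for the Euclidean ball of radius $r$ centered at $0$. A \emph{conformal coframe} for $g$ is an $\R^n$-valued $1$-form $\theta$ such that $\sum_a(\theta^a)^2$ is a positive multiple of $g$. A metric on $U\subset\R^n$ is \emph{$\kappa$-flat} if it has a smooth conformal coframe with
\begin{equation}\label{gauge}
\norm{\theta-dx}_{L^\infty(U)}+\norm{d\theta}_{L^n(U)}\le\kappa.
\end{equation}
This condition is invariant under similarities. A \emph{$\kappa$-flat chart} on $(M,g)$ is a smooth embedding $\phi:\ol B_1\to M$ such that $\phi^*g$ is $\kappa$-flat. For small $\kappa$, a multiple of $\phi^*g$ is then within $C\kappa$ of the Euclidean metric at every point.

We need a coarse noncollapsing hypothesis. Let $A\ge10$. A complete manifold is \emph{$A$-regular} if the following hold for all $p\in M$ and $0<r\le1$, for every connected Riemannian covering $\tilde U$ of $B(p,Ar)$, and for every $\tilde p$ over $p$:
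\begin{enumerate}
\item[(R1)] $A^{-1}r^n\le\Vol B(\tilde p,r)\le Ar^n$;
\item[(R2)] any two points at distance $r$ from $\tilde p$ can be joined in $\tilde U\setminus B(\tilde p,r/A)$.
\end{enumerate}
Uniformly elliptic metrics on $\R^n$ have this property, and so do noncollapsed manifolds with Ricci curvature bounded below (Lemma \ref{examples}).

\begin{thm}\label{thm_gauge}
There are $\eps_0,c,C>0$, depending only on $n$ and $A$, with the following property. Let $(M,g)$ be $A$-regular, let $0<r\le1$ and $0<\eps\le\eps_0$, and suppose that
\[
\norm{W}_{L^{n/2}(B(p,r))}\le\eps.
\]
Then there is a $C\eps$-flat chart $\phi$ with $\phi(0)=p$ and
\[
B(p,cr)\subset\phi(B_{1/2}),\qquad \phi(\ol B_1)\subset B(p,r).
\]
\end{thm}

The estimate is a uniform one, although $W^{2,n/2}$ does not embed in $L^\infty$. The main application is the following finiteness theorem.

\begin{thm}\label{thm_finite}
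Given $n\ge4$ and $v,D,\Lambda>0$, there are only finitely many diffeomorphism types of closed $n$-manifolds admitting a metric with
\[
\Ric\ge-(n-1),\quad \Vol(M)\ge v,\quad \diam(M)\le D,\quad \int_M|W|^{n/2}\,dV\le\Lambda.
\]
Any Gromov--Hausdorff limit of such manifolds is a topological manifold outside a set of at most $C(n,v,D)\Lambda$ points.
\end{thm}

Theorem \ref{thm_gauge} also gives stable forms of the Weyl--Schouten theorem. In the first of them the metric is not assumed to be continuous, weakly differentiable, or close to a smooth metric in $L^\infty$.

\begin{thm}\label{thm_flat}
Let $n\ge4$.
\begin{enumerate}
\item[(a)] Let $g$ be a measurable metric on an open set in $\R^n$. Suppose that $g$ is the almost everywhere limit of smooth metrics $g_k$ with $K^{-2}I\le g_k\le K^2I$ and $\norm{W(g_k)}_{L^{n/2}}\to0$. Then near every point there is a quasiconformal homeomorphism $y$ such that $Dy^tDy$ is almost everywhere a multiple of $g$.
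\item[(b)] Let $(M,g)$ be closed and $A$-regular, with $\Vol(M)\le A$, and let $\eta>0$. If $\norm{W}_{L^{n/2}}\le\eps(n,A,\eta)$, then $M$ has a locally conformally flat metric $g'$ with $g\le g'\le(1+\eta)g$.
\item[(c)] Let $(M,g)$ be complete, with $\Ric\ge0$ and $\Vol B(p,r)\ge vr^n$ for all $r$. If $\norm{W}_{L^{n/2}}\le\eps(n,v)$, then $M$ is diffeomorphic to $\R^n$.
\end{enumerate}
\end{thm}

There are several earlier finiteness theorems with integral curvature bounds. Anderson and Cheeger \cite{AC} assumed a two-sided Ricci bound and an $L^{n/2}$ bound for the full curvature tensor. Cheeger and Naber \cite{CN} removed the integral bound when $n=4$, and Jiang and Wei \cite{JW} removed the upper Ricci bound in all dimensions. Theorem \ref{thm_finite} strengthens the result of Jiang and Wei by requiring the integral bound only for the Weyl tensor. This is a larger class: rounding the tips of $dr^2+a^2\sin^2r\,g_{S^{n-1}}$, $a<1$, gives metrics with $W=0$ and unbounded $\int|\mathrm{Rm}|^{n/2}$. In particular, small Weyl energy does not make balls close to Euclidean balls in the Gromov--Hausdorff sense. The bound on $W$ cannot be dropped, by Perelman's examples \cite{P}, and lens spaces show that the volume bound cannot be dropped. In dimension three, where $W$ vanishes, noncollapsed Ricci limit spaces are always manifolds \cite{ST}.

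In conformal geometry, compactness theorems for Bach flat metrics were proved in \cite{A2}, \cite{TV}; Theorem \ref{thm_gauge} assumes no equation. The flatness criterion of \cite{LS} was extended to $W^{1,n}\cap C^\alpha$ metrics in \cite{JLS}, and other elliptic gauges and regularity results are given in \cite{LL}, \cite{ACR}. The condition in Theorem \ref{thm_flat}(a) is sufficient, and we do not know whether it is necessary.

Let us describe the argument. Instead of solving an elliptic equation for the coordinates, we first choose a coframe, using Uhlenbeck's theorem \cite{U}. We then find coordinates adapted to it from the estimate of Bourgain and Brezis \cite{BB}, which is the source of the uniform bound. (Coframes were used to construct bi-Lipschitz coordinates in \cite{HKe}.) This shows that a $\kappa_0$-flat chart can be improved to a $C\eps$-flat one. The size of the chart is then bounded below by a blow-up argument modeled on \cite{A}, in which the rigidity comes from the Zorich--Gromov injectivity theorem \cite{Z}. The proof of Theorem \ref{thm_finite} uses a decomposition into bodies and necks, as in \cite{AC}, \cite{CN}, with conformal charts in place of harmonic ones.

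\section{Construction of the gauge}\label{sec_gauge}

In this section and the next, constants depend only on $n$. The \emph{dilatation} of a local diffeomorphism is the supremum of the ratio of the largest to the smallest singular value of its differential. We use the following standard consequences of Liouville's theorem and of the compactness of quasiconformal maps \cite{IM}, \cite{R}.
\begin{enumerate}
\item[(S1)] Let $f_k$ be smooth embeddings of a domain in $\R^n$ into $\R^n$, with dilatations tending to $1$. If they converge locally uniformly to a nonconstant map $f$, then $f$ is a M\"obius map and $Df_k\to Df$ in $L^n_{\mathrm{loc}}$.
\item[(S2)] For each $\eta>0$ there is $\delta>0$ such that any smooth embedding $f:B(x,r/\delta)\to\R^n$ with dilatation at most $1+\delta$ admits a similarity $T$ for which $|T^{-1}f-\id|\le\eta r$ on $B(x,r)$ and the mean of $|D(T^{-1}f)-I|$ over $B(x,r)$ is at most $\eta$.
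\end{enumerate}
We also use the regularized Poincar\'e operator $\mathcal K$ on $B_1$. It satisfies $d\mathcal K+\mathcal Kd=I$ on forms of positive degree, and it maps $W^{s,p}(B_1)$ boundedly to $W^{s+1,p}(B_1)$ for $s\in\R$ and $1<p<\infty$ \cite{CM}.

\subsection{Choice of the coframe}

The Levi-Civita form $\omega_\theta$ of a coframe is the $\so$-valued $1$-form with $d\theta+\omega_\theta\wedge\theta=0$. The norms of $\omega_\theta$ and $d\theta$ in the metric $\sum(\theta^a)^2$ are pointwise comparable. For a $1$-form $\xi=\xi_a\theta^a$, put $(S_\theta\xi)_{ab}=\xi_b\theta^a-\xi_a\theta^b$. Any other conformal coframe is $H\theta$, where $H=e^uQ$ and $Q$ is orthogonal. Differentiation gives
\begin{equation}\label{transform}
Q^{-1}\omega_{H\theta}Q=\omega_\theta+S_\theta du-Q^{-1}dQ.
\end{equation}
The $L^n$ norm of a $1$-form is conformally invariant. So is the $L^{n/2}$ norm of the Weyl tensor, which we regard as an $\so$-valued $2$-form.

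Let $\Pi$ be the orthogonal projection on $\Lambda^2\R^n\otimes\so$ whose kernel consists of the forms
\[
P_b\wedge dx^a-P_a\wedge dx^b,\qquad P_a=P_{ac}\,dx^c,\quad P_{ac}=P_{ca}.
\]
Applied to the components of a curvature tensor in an orthonormal frame, $\Pi$ gives the Weyl tensor. The first lemma is a linear version of the classical Weyl--Schouten argument.

\begin{lemma}\label{linear}
Let $\alpha\in L^n(B_1)$ be an $\so$-valued $1$-form. There are a function $v$ and an $\so$-valued function $b$ in $W^{1,n}(B_1)$ with $\norm{dv}_n+\norm{db}_n\le C\norm{\alpha}_n$ and
\[
\norm{\alpha-db-S_{dx}dv}_n\le C\norm{\Pi d\alpha}_{W^{-1,n}}.
\]
\end{lemma}

\begin{proof}
Write $d\alpha_{ab}=E_{ab}+P_b\wedge dx^a-P_a\wedge dx^b$ with $E=\Pi d\alpha$, and let $e=\norm{E}_{W^{-1,n}}$. Then $dP_b\wedge dx^a-dP_a\wedge dx^b=-dE_{ab}$.

We check that the map $(Z_a)\mapsto(Z_b\wedge dx^a-Z_a\wedge dx^b)$ on $n$-tuples of $2$-forms is injective. There is no summation in this paragraph. For an element of the kernel, $Z_b\wedge dx^b\wedge dx^a=0$ for all $a,b$. Since $n\ge4$, this gives $Z_b\wedge dx^b=0$, so $Z_b=dx^b\wedge\sum_{c\ne b}z_{bc}\,dx^c$. The equations now say that $z_{ac}+z_{bc}=0$ for distinct $a,b,c$. There are at least three indices different from $c$, so $z=0$.

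Hence $\norm{dP_a}_{W^{-2,n}}\le Ce$. With $\xi_a=\mathcal KP_a$ we get $\norm{P_a-d\xi_a}_{W^{-1,n}}\le Ce$. By the symmetry of $P$, the form $\xi=\xi_a\,dx^a$ has $\norm{d\xi}_{W^{-1,n}}\le Ce$. Thus $v=\mathcal K\xi$ satisfies $\norm{\xi-dv}_n\le Ce$. It follows that $\gamma=\alpha-S_{dx}dv$ has $\norm{d\gamma}_{W^{-1,n}}\le Ce$, and we take $b=\mathcal K\gamma$. All the operators used are bounded, which gives the bounds for $dv$ and $db$.
\end{proof}

\begin{lemma}\label{coframe}
Let $\kappa$ be small, and let $\theta$ be a smooth conformal coframe for $g$ on $\ol B_1$ satisfying \eqref{gauge}. Suppose that $\norm{W}_{n/2}\le\eps$, where $0<\eps\le\kappa$. Then there is a smooth map $H=e^uQ$ on $\ol B_1$ with
\[
\norm{H^{-1}dH}_n\le C\kappa,\qquad \norm{\omega_{H\theta}}_n\le C\eps.
\]
\end{lemma}

\begin{proof}
Let $X_c$ be the frame dual to $\theta$, and write $\theta^1\wedge\dots\wedge\theta^n=J\,dx$. For any function $f$,
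\[
JX_cf=\partial_i(JX_c^if)-f\,\partial_i(JX_c^i).
\]
Here $JX_c^i=\delta_c^i+O(\kappa)$. Also $|\partial_i(JX^i_c)|\le C|d\theta|$, because this divergence is, up to sign, the exterior derivative of a product of $n-1$ of the forms $\theta^a$. Consequently every smooth $1$-form $\alpha$ satisfies
\begin{equation}\label{perturb}
J\,d\alpha(X_c,X_d)=d\alpha(\partial_c,\partial_d)+\partial_iF^i+G,\quad |F|\le C\kappa|\alpha|,\quad |G|\le C|d\theta||\alpha|.
\end{equation}

Suppose that we have a smooth $H=e^uQ$. Put $\alpha=Q^{-1}\omega_{H\theta}Q$, $\beta=Q^{-1}dQ$, and
\[
a=\norm{\alpha}_n,\qquad h=\kappa+\norm{du}_n+\norm{dQ}_n.
\]
By \eqref{transform}, $a\le Ch$. Assume that $h$ is small and $a\ge\eps$. The Levi-Civita form of $e^u\theta$ is $\alpha+\beta$. Since $d\beta+\beta\wedge\beta=0$, its curvature is
\[
d\alpha+\alpha\wedge\alpha+\alpha\wedge\beta+\beta\wedge\alpha.
\]
Evaluate this on $(X_c,X_d)$, multiply by $J$ and apply $\Pi$. From \eqref{perturb} and the embedding $L^{n/2}\subset W^{-1,n}$ we obtain
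\[
\norm{\Pi d\alpha}_{W^{-1,n}}\le C(\eps+ha).
\]
By Lemma \ref{linear} and approximation, there are $v,b$, smooth on $\ol B_1$, such that
\[
\alpha=db+S_\theta dv+\zeta,\qquad\norm{\zeta}_n\le C(\eps+ha),\qquad\norm{dv}_n+\norm{db}_n\le Ca.
\]
The Levi-Civita form of $e^{u-v}Q\theta$ is $Q(db+\zeta)Q^{-1}$.

The connection $\gamma=Q\,db\,Q^{-1}$ has curvature bounded by $C(|dQ||db|+|db|^2)$, whose $L^{n/2}$ norm is at most $Cha$. Uhlenbeck's theorem \cite{U} states that a smooth connection on $\ol B_1$ whose curvature $F$ is small in $L^{n/2}$ is gauge equivalent to one with $W^{1,n/2}$ norm at most $C\norm{F}_{n/2}$. The gauge transformation lies in $W^{2,p}$ for some $p>n/2$, so it can be approximated by smooth ones in $C^0\cap W^{1,n}$. We therefore get a smooth orthogonal $Q'$ with
\[
\norm{Q'\gamma Q'^{-1}-dQ'\,Q'^{-1}}_n\le C(\eps+ha).
\]
In particular $\norm{dQ'}_n\le Ca$. For $H'=e^{u-v}Q'Q$ the new values of $a$ and $h$ satisfy
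\[
a'\le C_1(\eps+ha),\qquad h'\le h+C_1a,
\]
where we may assume $C_1\ge1$.

Start from $H=I$, for which $a\le C\kappa$ and $h=\kappa$. As long as $a>4C_1\eps$ and $h\le1/(4C_1)$, each step at least halves $a$. Thus $h\le C\kappa$ at all steps, and after finitely many steps $a\le4C_1\eps$.
\end{proof}

\subsection{Choice of the coordinates}

\begin{lemma}\label{bb}
Let $U$ be a ball or $\R^n$, and let $\alpha$ be a continuous $1$-form on $U$ with $\norm{d\alpha}_n\le\eps$, where $\eps>0$. There is a smooth function $y$ with $|\alpha-dy|\le C\eps$ on $U$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5]{BB}, for each $1$-form $\beta\in W^{1,n}(\R^n)$ there is a bounded $1$-form $\beta'$ with $d\beta'=d\beta$ and $\norm{\beta'}_\infty\le C\norm{d\beta}_n$. If $U=B_1$, apply this to an extension of $\mathcal Kd\alpha$. Then $\alpha-\beta'=dy$ on $U$, with $y$ locally Lipschitz. The estimate is scale invariant, so it holds on all balls, and on $\R^n$ by the Arzel\`a--Ascoli theorem. Since $\alpha$ is continuous, mollification and a partition of unity make $y$ smooth at the cost of doubling $C$.
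\end{proof}

The lemma cannot be applied directly to $H\theta$, because we have no bound for $H$ and the error must be small relative to $H\theta$. We get around this by a continuity argument.

\begin{prop}\label{improve}
There is $\kappa_0>0$ with the following property. If $g$ is $\kappa_0$-flat on $\ol B_1$ and $\norm{W}_{n/2}\le\eps$, where $0<\eps\le\kappa_0$, then there is a $C\eps$-flat chart $\psi:\ol B_1\to B_{3/4}$ for $g$ with $\psi(0)=0$ and $B_{1/8}\subset\psi(B_{1/2})$.
\end{prop}

\begin{proof}
Take $\theta$ and $H$ as in Lemma \ref{coframe}. Let $\chi\in C_c^\infty(B_1)$ be a fixed cutoff equal to $1$ on $B_{3/4}$, and put $\tilde\theta=dx+\chi(\theta-dx)$ on $\R^n$. Let $\pi(x)=x$ for $|x|\le1$ and $\pi(x)=x/|x|^2$ for $|x|\ge1$. Consider the locally Lipschitz coframes
\[
\theta_t(x)=H(t\pi(x))\,\tilde\theta(x),\qquad0\le t\le1,
\]
and measure all norms in the complete metric $\sum(\theta_t^a)^2$. For $t>0$ the map $t\pi$ is conformal almost everywhere and at most two-to-one. Hence $\norm{d\theta_t}_n\le C\kappa_0$ for all $t$.

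Suppose that $y$ is a smooth diffeomorphism of $\R^n$ with $|dy-\theta_t|\le1/2$ in operator norm. Lemma \ref{bb}, applied in the coordinates $y$, gives a smooth map $y'$ with $|dy'-\theta_t|\le C\kappa_0\le1/4$. By completeness $y'$ is a covering of $\R^n$, hence a diffeomorphism. Since $H$ is continuous on $\ol B_1$, there is $\tau>0$ independent of $t$ such that $|dy'-\theta_s|\le1/2$ for $|s-t|\le\tau$. We start from $t=0$ and $y=H(0)x$. After finitely many steps we obtain a diffeomorphism $y$ with $|dy-\theta_1|\le C\kappa_0$.

The Euclidean dilatation of $y$ is at most $1+C\kappa_0$. By (S2) we may compose $y$ with a similarity, and $\theta_1$ with its linear part, so that $y(0)=0$ and $|y(x)-x|\le1/100$ on $B_1$. Then $B_{3/5}\subset y(B_{3/4})$. On $B_{3/4}$ the form $\theta_1$ is a conformal coframe for $g$ with $\norm{d\theta_1}_n\le C\eps$. Apply Lemma \ref{bb} once more, on the ball $B_{3/5}$ in the coordinates $y$. This gives $z=z(y)$ with $z(0)=0$ and $|dz-\theta_1|\le C\eps$. As $|Dz-I|\le C\kappa_0$, the map $z$ is an embedding whose image contains $\ol B_{1/2}$. The chart $\psi(x)=y^{-1}(z^{-1}(x/2))$, with the coframe $2\psi^*\theta_1$, has the required properties.
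\end{proof}

\section{Changes of coordinates}

Two $\kappa$-flat charts differ by an almost conformal map, but the derivative of this map may rotate and stretch without bound on small sets. Charts therefore cannot be patched by a partition of unity. This section provides a substitute.

A sequence of metrics is \emph{asymptotically standard} on $U\subset\R^n$ if on each $U'\Subset U$ its terms are eventually defined and $\kappa_k$-flat, with $\kappa_k\to0$.

\begin{lemma}\label{transition}
Let $f_k:U\to\R^n$ be smooth embeddings converging locally uniformly to the identity. Let $\theta_k$ and $H_k\theta_k$ be conformal coframes for $g_k$ which satisfy \eqref{gauge}, with $\kappa=\kappa_k\to0$, in the coordinates $x$ and $f_k$ respectively. Then $H_k^{-1}Df_k\to I$ uniformly, and $H_k^{-1}dH_k\to0$ in $L^n_{\mathrm{loc}}$.
\end{lemma}

\begin{proof}
The first claim follows by comparing the two inequalities \eqref{gauge}. We drop the index $k$ and write $H=e^uQ$. By \eqref{transform},
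\[
\beta:=Q^{-1}dQ=S_\theta du+\zeta,\qquad\norm{\zeta}_n\to0.
\]
So it is enough to estimate $du$. Take the double trace of $d\beta=-\beta\wedge\beta$. The double trace of $d(S_{dx}du)$ is $2(1-n)\Delta u$, and thus
\[
\Delta u=\operatorname{div}F+G,\qquad|F|\le C(\kappa|du|+|\zeta|),\qquad|G|\le C(|du|^2+|\zeta|^2).
\]
For a ball $B$ with $2B\subset U$, put $N=\norm{du}_{L^n(2B)}$. The interior Calder\'on--Zygmund estimate gives
\begin{equation}\label{cz}
\norm{du}_{L^n(B)}\le C\Big(\kappa N+N^2+\inf_{c\in\R}\frac1{|2B|}\int_{2B}|u-c|\Big)+o(1).
\end{equation}

Fix $U'\Subset U$ and a small $\eta>0$. Let $m_k(t)$ be the maximum of $\norm{du_k}_{L^n(B)}$ over the balls $B=B(x,t\operatorname{dist}(x,\partial U'))$, $x\in U'$. It is continuous in $t$ and vanishes at $t=0$. Suppose that $m_k(1/10)\ge\eta$ along a subsequence. Choose $t_k\le1/10$ with $m_k(t_k)=\eta$, and a ball $B^k$ attaining the maximum. A covering argument gives $N\le C\eta$ on $2B^k$.

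We may assume that the radii of the balls $B^k$ converge. Use (S1) if the limit is positive and (S2) if it is zero. In both cases there are constants $c_k$ such that $u_k-c_k\to0$ in normalized measure on $2B^k$. By the Poincar\'e inequality the means of $|u_k-c_k|$ tend to zero as well. Now \eqref{cz} gives $\eta\le C\eta^2$, which is false for small $\eta$. Hence $m_k(1/10)\to0$.
\end{proof}

For an invertible matrix $B$ put $\mathcal P(B)=|\det B|^{1/n}B(B^tB)^{-1/2}$. This is a smooth retraction onto the conformal matrices, and $\mathcal P(BH)=\mathcal P(B)H$ when $H$ is conformal.

\begin{lemma}\label{local}
Being asymptotically standard is a local property, and it is invariant under M\"obius changes of coordinates.
\end{lemma}

\begin{proof}
Let $\theta_i$ be coframes on finitely many open sets $U_i$ satisfying \eqref{gauge} with $\kappa\to0$, and write $\theta_i=H_{ij}\theta_j$. By Lemma \ref{transition} with $f_k=\id$, we have $H_{ij}\to I$ uniformly and in $W^{1,n}_{\mathrm{loc}}$. If $(\chi_i)$ is a partition of unity, then $\mathcal P(\sum_i\chi_iH_{ij})\theta_j$ is independent of $j$ and is the required coframe. For a M\"obius map $\gamma$ use the coframe $D\gamma\,\theta$, whose exterior derivative is $d(D\gamma)\wedge(\theta-dx)+D\gamma\,d\theta$.
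\end{proof}

We will use the following consequence of degree theory. A local diffeomorphism of $U$ that is sufficiently close to the identity is injective on a given $U'\Subset U$, and its image contains $U'$. The first part of the next lemma is in the spirit of \cite{TuV}.

\begin{lemma}\label{interpolate}
For each $\eta>0$ there is $\delta>0$ with the following property. Let $U'\Subset U\subset\R^n$ be open, and let $K_0,K_1\subset\R^n$ be disjoint compact sets. Let $f_k:U\to\R^n$ be smooth embeddings with dilatation at most $1+\delta$ which converge locally uniformly to the identity. For large $k$ there are smooth embeddings $\tilde f_k:U'\to\R^n$, with dilatation at most $1+\eta$, which converge uniformly to the identity and satisfy
\[
\tilde f_k=\id\ \text{ near }K_0\cap U',\qquad\tilde f_k=f_k\ \text{ near }K_1\cap U'.
\]
If $g_k$ and $(f_k)_*g_k$ are asymptotically standard on $U$, then $(\tilde f_k)_*g_k$ is asymptotically standard on $U'$.
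\end{lemma}

\begin{proof}
We work on a set slightly larger than $U'$. Choose a small $\rho_0>0$ and a smooth function $0\le\rho\le\rho_0$ such that $|\nabla\rho|\le1$, $\rho=0$ near $K_1$, and $\rho=\rho_0$ on a neighborhood $V$ of $K_0$. Let $\chi\in C_c^\infty(V)$ be equal to $1$ near $K_0$. With a radial mollifier $\varphi$ supported in $B_1$, define
\[
f^\rho(x)=\int f(x+\rho(x)z)\varphi(z)\,dz,\qquad\tilde f_k=\chi\,\id+(1-\chi)f_k^\rho.
\]
These maps are smooth, and $f_k^\rho\to\id$ in $C^1$ where $\rho=\rho_0$. At a zero of $\rho$ we have $Df_k^\rho=Df_k$.

Fix $\eta'>0$, and let $\delta$ be given by (S2). For large $k$ and every $x$ with $\rho(x)>0$ there is a similarity $T$ with $|T^{-1}f_k-\id|\le\eta'\rho(x)$ on $B(x,\rho(x))$. This follows from (S2) when $\rho(x)$ is below a fixed threshold, and from uniform convergence otherwise. The operation $f\mapsto f^\rho$ fixes affine maps, and the gradient of its kernel is $O(\rho^{-n-1})$. Hence
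\[
|D(T^{-1}f_k^\rho)(x)-I|\le C\eta'.
\]
This proves the bound on the dilatation, and injectivity follows from the remark before the lemma.

For the last claim take coframes $\theta_k$ and $H_k\theta_k$ as in Lemma \ref{transition}, with $H_k=e^{u_k}Q_k$. Put
\[
\tilde H_k=e^{(1-\chi)u_k^\rho}\,\mathcal P\big(\chi I+(1-\chi)Q_k^\rho\big).
\]
By (S1) and Lemma \ref{transition}, $u_k\to0$ and $Q_k\to I$ in $W^{1,n}_{\mathrm{loc}}$. By the Poincar\'e inequality, the means over $B(x,\rho(x))$ of $|u_k-u_k^\rho(x)|$ and $|Q_k-Q_k^\rho(x)|$ tend to zero uniformly in $x$. Thus $Q_k^\rho$ is uniformly close to the orthogonal group. The gradients of $u_k^\rho$ and $Q_k^\rho$ are bounded by a constant times the local maximal functions of $|du_k|$ and $|dQ_k|$. Therefore $\tilde H_k^{-1}d\tilde H_k\to0$ in $L^n$.

We may now let $\eta'\to0$ as $k\to\infty$. By (S1) and (S2), the mean of $|D(T^{-1}f_k)-I|$ over $B(x,\rho(x))$ also tends to zero uniformly. On most of this ball, $H_k$ is therefore relatively close both to $DT$ and to $e^{u_k^\rho(x)}Q_k^\rho(x)$. It follows that $\tilde H_k^{-1}D\tilde f_k\to I$ uniformly. Together with \eqref{transform}, this shows that $\tilde H_k\theta_k$ satisfies \eqref{gauge} in the coordinates $\tilde f_k$, with $\kappa\to0$.
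\end{proof}

\section{Convergence results}

From now on constants may also depend on $A$. We first verify the examples from the introduction.

\begin{lemma}\label{examples}
A metric on $\R^n$ with $K^{-2}I\le g\le K^2I$ is $A$-regular with $A=A(n,K)$. A complete manifold with $\Ric\ge-(n-1)$ and $\Vol B(p,1)\ge v$ for all $p$ is $A$-regular with $A=A(n,v)$.
\end{lemma}

\begin{proof}
In the first case, take $A>2K^2$. Any covering of $B(p,Ar)$ is trivial over the closed Euclidean ball of radius $Kr$ about $p$. The sphere of radius $r$ lies in the connected annulus $r/K\le|x-p|\le Kr$. This gives (R1) and (R2) for large $A$.

In the second case, the upper bound in (R1) is Bishop's inequality. The lower bound holds on $M$ by the Bishop--Gromov inequality, and a ball in a covering projects onto the ball of the same radius. Let $y,z$ be at distance $r$ from $\tilde p$. If (R2) fails for them, every minimizing geodesic from $B(y,r/2)$ to $B(z,r/2)$ meets $B(\tilde p,r/A)$. It then has length at least $r/A$ inside $B(\tilde p,2r/A)$. Apply the segment inequality \cite[Theorem 2.11]{CC1} to the indicator function of this last ball. It gives $(r/A)r^{2n}\le C(n,v)\,r^{n+1}(r/A)^n$, which is false for large $A$.
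\end{proof}

We note three properties of $A$-regular manifolds. By (R1), $M$ is not contained in a ball of radius $1/A$. By (R2), for $r\le1$ any two points outside $B(p,r)$ can be joined outside $B(p,r/A)$. Finally, for $0<2a\le b\le1$, the function $w=\min\{1,\log^+(d(p,\cdot)/a)/\log(b/a)\}$ satisfies
\begin{equation}\label{capacity}
\int_M|\nabla w|^n\,dV\le C(\log(b/a))^{1-n}.
\end{equation}
Put $r_A=1/(4A)$.

\subsection{Limits of charts}

By (R1), any sequence of pointed $A$-regular manifolds, rescaled by factors at least $1$, has a subsequence converging in the pointed Gromov--Hausdorff sense to a proper length space $X$. We regard $M_k$ and $X$ as subsets of one metric space. For a compact $K\subset X$, a map on $M_k$ is defined \emph{near $K$} if it is defined on the points within a fixed positive distance of $K$.

We say that embeddings $\phi_k:Y\to M_k$ \emph{converge as charts} if they converge locally uniformly to an open embedding $\phi:Y\to X$, and if near each compact subset of $\phi(Y)$ the inverses $\phi_k^{-1}$ are eventually defined and converge to $\phi^{-1}$.

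The next lemma is an instance of the distortion estimates of Heinonen and Koskela \cite{HK}.

\begin{lemma}\label{distortion}
Let $Y$ be a connected flat $n$-manifold without boundary. Consider smooth embeddings $\phi$ of $Y$ into $A$-regular manifolds, with dilatation at most $2$ and with image in a ball of radius $r_A$. Put
\[
l(z,t)=\min_{d(z,z')=t}d(\phi(z),\phi(z')),\qquad\text{so that}\quad B(\phi(z),l(z,t))\subset\phi(B(z,t)).
\]
Let $E\subset Y$ be a compact set with at least two points, and let $t>0$ be small depending on $E$. Then $l(z,t)$ is comparable to $\diam\phi(E)$ for $z\in E$, with constants independent of $\phi$.

Suppose that, after rescaling, $M_k\to X$ and the sets $\phi_k(E)$ stay at bounded distance from the base points, with diameters bounded above and below. Then a subsequence of $\phi_k$ converges as charts.
\end{lemma}

\begin{proof}
Let $L(z,t)$ be the maximum of $d(\phi(z),\phi(z'))$ over $d(z,z')\le t$. We claim that if $B(z,4t)$ is a Euclidean ball in $Y$, then
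\begin{equation}\label{weakqs}
L(z,2t)\le C\,l(z,t).
\end{equation}
Write $L$ and $l$ for the two quantities and $q=\phi(z)$, and assume $L>2Al$. There is a curve from $z$ to $\partial B(z,t)$ whose image lies in $\ol B(q,l)$. The point at distance $L$ from $q$ can be joined to a point outside $\phi(Y)$ without entering $B(q,L/A)$. This gives a curve from $\ol B(z,2t)$ to $\partial B(z,3t)$ whose image avoids $B(q,L/A)$. Pull back the function in \eqref{capacity}, centered at $q$, with $a=l$ and $b=L/A$. It is $0$ on the first curve and $1$ on the second, so its $n$-energy is at least $c(n)$ by the Loewner estimate in a Euclidean ball \cite{HK}. This proves \eqref{weakqs}.

If $d(z,z')\le t$, then $l(z',t)\le2L(z,2t)\le C\,l(z,t)$. The comparability statement follows from this and \eqref{weakqs} by using chains of balls. It also follows that in the second statement $l(z,t)$ is bounded above and below, for fixed small $t$, on each compact subset of $Y$.

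For equicontinuity, let $s$ be small and choose $z_j$ at distance $4^js$ from $z$, for all $j\ge0$ with $4^js\le t$. The balls $B(z_j,4^js/2)$ are disjoint. By \eqref{weakqs}, the image of each contains a ball of radius $cL(z,s)$. By (R1), we obtain $L(z,s)^n\le C/\log(t/s)$. The Arzel\`a--Ascoli theorem gives a limit. The lower bounds for $l$ show that it is injective and open, and that the inverses converge.
\end{proof}

\begin{prop}\label{glue}
There is $\delta_0=\delta_0(n)>0$ for which the following hold. Let $M_k\to X$, let $\Omega\subset X$ be open, and let $K\subset\Omega$ be compact.
\begin{enumerate}
\item[(a)] Suppose that $\Omega$ is covered by limits of $o(1)$-flat charts. Then these limits define a flat conformal structure on $\Omega$. For large $k$ there are smooth embeddings $\Phi_k$ of a neighborhood of $K$ into $M_k$ which converge as charts to the identity, and for which $\Phi_k^*g_k$ is asymptotically standard in conformal coordinates.
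\item[(b)] Suppose also that $N_k\to X$, and that $\Omega$ is covered by common limits of charts $\phi_k$ on $M_k$ and $\psi_k$ on $N_k$ with dilatation at most $1+\delta_0$. For large $k$ there are smooth embeddings $F_k$ into $N_k$, defined near $K$ in $M_k$, which converge to the identity. If such embeddings $G_k$, with dilatation at most $1+\delta_0$, are given near a compact set $K'\subset K$, we may take $F_k=G_k$ near $K'$. In the situation of (a), one of the two sequences may be the constant sequence $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with (b). The set $K$ has covering dimension at most $n$. It is therefore the union of $n+1$ finite families of compact sets, where the members of each family are disjoint and each member lies in one limit chart. Starting from $G_k$, we extend the maps over one family at a time.

Suppose that $F_k$ is defined near a compact set $E$. Let $E'\subset\phi(B_t)$, $t<1$, be a member of the next family. The maps $f_k=\psi_k^{-1}\circ F_k\circ\phi_k$ are defined on a fixed neighborhood of $\phi^{-1}(E)\cap\ol B_t$ and converge to the identity. Lemma \ref{interpolate} modifies them so that they are unchanged on a smaller neighborhood of this set and equal to the identity outside an intermediate one. The modified maps $\tilde f_k$ extend by the identity to $B_t$. Then $\psi_k\circ\tilde f_k\circ\phi_k^{-1}$ extends $F_k$ to a neighborhood of $E\cup E'$.

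We do this on disjoint neighborhoods of the members of the family. There are only $n+1$ stages, so for small $\delta_0(n)$ the lemma applies at each stage. The resulting maps are local diffeomorphisms converging to the identity. By degree theory they are embeddings near $K$.

In (a), the transition maps between limit charts are locally M\"obius by (S1). Carry out the same construction with $N_k=\Omega$ and $\psi_k=\phi$. By Lemma \ref{local} and the last part of Lemma \ref{interpolate}, $(F_k)_*g_k$ remains asymptotically standard at each stage. Take $\Phi_k=F_k^{-1}$.
\end{proof}

\subsection{The blow-up argument}

A conformal $n$-manifold is \emph{parabolic} if for each compact set there are compactly supported functions, equal to $1$ on that set, with arbitrarily small $n$-energy. We need the following case of the Zorich--Gromov theorem \cite{Z}. A short proof is given in Appendix \ref{app}.

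\begin{prop}\label{zorich}
A simply connected, parabolic, locally conformally flat manifold of dimension $n\ge3$ with $j<\infty$ ends is conformally diffeomorphic to the complement of $j$ points in $S^n$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm_gauge}]
We may assume $r\le r_A$. By Proposition \ref{improve} and Lemma \ref{distortion}, it suffices to find a $\kappa_0$-flat chart satisfying the two inclusions.

Suppose that this fails. There are then balls $\Omega_k=B(p_k,r_k)\subset M_k$ with $\norm{W}_{L^{n/2}(\Omega_k)}\to0$ and $\sigma_k(p_k)\le r_k/k$. Here $\sigma_k(q)$ is the supremum of those $t$ for which some $\kappa_0$-flat chart with image in $\Omega_k$ satisfies $\phi(0)=q$ and $B(q,t)\subset\phi(B_{1/2})$. Since $g_k$ is smooth, $\sigma_k$ has a positive lower bound on each compact subset of $\Omega_k$.

Starting from $p_k$, move from a point $q$ to a point of $B(q,\sqrt k\sigma_k(q))$ at which $\sigma_k<\sigma_k(q)/2$, as long as this is possible. The total displacement is at most $2r_k/\sqrt k$, so the process stops at some $q_k$. Rescale so that $\sigma_k(q_k)=1$. Then $\sigma_k\ge1/2$ on $B(q_k,\sqrt k)\subset\Omega_k$. Pass to a limit $(X,q)$, which is noncompact by (R1).

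Each point of $B(q_k,\sqrt k)$ is the center of a $\kappa_0$-flat chart with $l(0,1/2)\ge1/3$. By restricting to a smaller ball we arrange equality. Proposition \ref{improve} and Lemma \ref{distortion}, with a diagonal argument, now show that $X$ is covered by limits of $o(1)$-flat charts. So $X$ has a flat conformal structure, and we have the maps $\Phi_k$ of Proposition \ref{glue}(a) on any compact set.

We claim that $X$ is conformally $\R^n$. Let $\tilde X$ be its universal cover. For fixed $r$ and large $k$, pull this covering back by $\Phi_k^{-1}$ to $B(q_k,Ar)$, and let $(\tilde U_k,\tilde q_k)$ be the component of the base point. Let $K\subset\tilde X$ be a compact connected set containing the base point. Covering $K$ by finitely many sheets over small balls, we see that its copy in $\tilde U_k$ lies in $B(\tilde q_k,R)$, where $R$ depends only on $K$, provided $r$ and then $k$ are large.

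If $K$ contains $N$ points over $q$, then $B(\tilde q_k,2R)$ covers $B(q_k,R)$ at least $N$ times. By (R1), $N\le2^nA^2$. Thus $\pi_1(X)$ is finite.

Suppose that a compact set $K'$ separates two ends of $\tilde X$. Choose paths in $\tilde X\setminus K'$ tending to these ends, and choose $K$ containing $K'$ and their initial points. For $r>AR$, the copies of both paths reach distance $r$ from $\tilde q_k$. By (R2) they can be joined outside the copy of $K$, which is a contradiction. Thus $\tilde X$ has one end.

Pulling back the functions $1-w$ from \eqref{capacity} by $\Phi_k$ shows that $X$, and hence $\tilde X$, is parabolic. By Proposition \ref{zorich}, $\tilde X=\R^n$. The deck group is a finite group of similarities. It has a fixed point, and so it is trivial. This proves the claim.

Identify $(X,q)$ with $(\R^n,0)$, and choose $R$ so that $B_{R/4}$ contains the metric ball $B(q,3)$. By Lemma \ref{local}, the map $x\mapsto\Phi_k(Rx+\Phi_k^{-1}(q_k))$ is an $o(1)$-flat chart centered at $q_k$, with image in $\Omega_k$. It shows that $\sigma_k(q_k)\ge2$ for large $k$, a contradiction.
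\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_flat}]
For (a), use a cutoff to extend the metrics $g_k$ from a neighborhood of the given point to uniformly elliptic metrics on $\R^n$. Theorem \ref{thm_gauge} and Lemma \ref{distortion} give, along a subsequence, orientation preserving coordinates $y_k$ on a fixed ball. They have $g_k$-dilatation tending to $1$ and converge uniformly to a homeomorphism $y$. They are bounded in $W^{1,n}$, because $\int\det Dy_k\le|B_1|$. For a test function $\zeta\ge0$, weak lower semicontinuity and the weak continuity of Jacobians give
\[
\int\zeta\,|Dy\,g^{-1/2}|^n\sqrt{\det g}\,dx\le n^{n/2}\lim_{k\to\infty}\int\zeta\det Dy_k\,dx=n^{n/2}\int\zeta\det Dy\,dx.
\]
Here the norm is the Hilbert--Schmidt norm. The opposite inequality holds pointwise, with equality only if $Dy^tDy$ is a multiple of $g$. This proves (a).

If (b) fails, take a sequence of counterexamples with Weyl energy tending to zero. Their diameters are bounded by (R1). By Theorem \ref{thm_gauge} and Lemma \ref{distortion}, Proposition \ref{glue}(a) applies with $K=X$. The maps $\Phi_k$ are then diffeomorphisms from a closed conformally flat manifold with dilatation tending to $1$, a contradiction.

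In (c), every rescaling of $M$ is $A$-regular with $A=A(n,v)$. Theorem \ref{thm_gauge} therefore applies at all scales, and $M$ is an increasing union of smoothly embedded closed balls, each in the interior of the next. By the disc theorem of Palais and Cerf, such a manifold is diffeomorphic to $\R^n$.
\end{proof}

\section{Finiteness results}

In this section $M$ satisfies the hypotheses of Theorem \ref{thm_finite}, and constants may depend on $n,v,D$. By Lemma \ref{examples}, $M$ is $A$-regular. Write $\mu=|W|^{n/2}\,dV$. Let $V(p,r)\in(0,1]$ be the ratio of $\Vol B(p,r)$ to the volume of a hyperbolic ball of radius $r$. It is nonincreasing in $r$.

\subsection{Necks}

We call the pair $(p,s)$ \emph{$\eps$-good} if
\[
s\le\eps^2,\qquad\mu\big(B(p,s/\eps)\setminus B(p,\eps s)\big)\le\eps,\qquad V(p,\eps s)-V(p,s/\eps)\le\eps.
\]
For each $p$, at most $C(\eps,\Lambda)$ dyadic numbers $s\le1$ fail this condition. For a finite group $\Gamma\subset O(n)$ acting freely on the sphere, put $\mathcal C_\Gamma=(\R^n\setminus\{0\})/\Gamma$ and $\Sigma_\Gamma=S^{n-1}/\Gamma\subset\mathcal C_\Gamma$.

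\begin{lemma}\label{cone}
Let $(p_k,s_k)$ be $\eps_k$-good in $M_k$, with $\eps_k\to0$. A subsequence of $(M_k,s_k^{-2}g_k,p_k)$ converges to a space $(X,p)$ such that $X\setminus\{p\}$ is covered by limits of $o(1)$-flat charts. There is a conformal diffeomorphism $X\setminus\{p\}\cong\mathcal C_\Gamma$ under which $p$ corresponds to the origin, and $|\Gamma|\le N_0(n,v,D)$.
\end{lemma}

\begin{proof}
The charts come from Theorem \ref{thm_gauge} and Lemma \ref{distortion}. By the theorems of Cheeger and Colding on almost volume cones and volume convergence \cite{CC1}, \cite{CC2}, $X$ is a metric cone with vertex $p$ over a compact space $Z$, and $\mathcal H^{n-1}(Z)\ge n/A$.

The space $(Z,\mathcal H^{n-1})$ satisfies the condition $\mathrm{RCD}(n-2,n-1)$ \cite{K}, and so does its universal cover $\tilde Z$ \cite{MW}. The latter is simply connected, because $Z$ is a retract of the manifold $X\setminus\{p\}$ and hence locally contractible. The Bonnet--Myers and Bishop inequalities for such spaces \cite{DG} show that $\tilde Z$ is compact and $\mathcal H^{n-1}(\tilde Z)\le\Vol(S^{n-1})$. Thus $|\pi_1(Z)|\le N_0$.

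The universal cover $\tilde Z\times\R$ of $X\setminus\{p\}$ has two ends. It is parabolic, by \eqref{capacity} at small and at large radii and Proposition \ref{glue}(a). By Proposition \ref{zorich} it is conformally $\R^n\setminus\{0\}$. The deck transformations are M\"obius maps of finite order fixing $0$ and $\infty$, so they are orthogonal.
\end{proof}

Fix representatives of the finitely many conjugacy classes of groups $\Gamma$ with $|\Gamma|\le N_0$. For $\delta\le1/4$, a \emph{$\delta$-neck at $(p,s)$} is a smooth embedding
\[
\Psi:\{\delta<|x|<1/\delta\}/\Gamma\to B(p,r_A)\setminus\{p\}
\]
with dilatation at most $1+\delta$, such that $s\le d(p,\Psi(\Sigma_\Gamma))\le2s$ and $\Psi(\Sigma_\Gamma)$ bounds a compact domain $D(\Psi)\subset B(p,r_A)$ containing $p$. Every such neck satisfies
\begin{equation}\label{necksize}
\begin{gathered}
\diam\Psi(\Sigma_\Gamma)\ge s/A,\qquad B(p,s)\subset D(\Psi)\subset B(p,Cs),\\
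\Psi(\{1/2\le|x|\le2\}/\Gamma)\subset B(p,Cs)\setminus B(p,s/C).
\end{gathered}
\end{equation}
Indeed, if $q\in\Psi(\Sigma_\Gamma)$, then $p$ can be joined to a point outside $B(p,1/A)$ without entering $B(q,s/A)$. This gives the first inequality. The image of $\Psi$ omits $p$, so $l(z,t)\le d(p,\Psi(z))$, and Lemma \ref{distortion} gives the last inclusion. The bound for $D(\Psi)$ then follows from (R2).

Two necks have the same \emph{type} if they have the same group $\Gamma$ and there is a diffeomorphism $D(\Psi)\to D(\Psi')$ whose boundary map, read in the parametrizations $\Psi$ and $\Psi'$, is an isometry of $\Sigma_\Gamma$. This is an equivalence relation, also for necks in different manifolds.

\begin{prop}\label{neck}
\leavevmode
\begin{enumerate}
\item[(a)] For each $\delta$ there is $\eps>0$ such that there is a $\delta$-neck at every $\eps$-good pair.
\item[(b)] There are $\delta_1,\eps_1>0$ with the following property. If $(p,s)$ is $\eps_1$-good and $s/2\le s'\le s$, then any $\delta_1$-necks at $(p,s)$ and $(p,s')$ have the same type.
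\end{enumerate}
\end{prop}

\begin{proof}
In each case we take a sequence of counterexamples with $\eps_k\to0$, and in (b) also $\delta_k\to0$. We apply Lemma \ref{cone}.

For (a), compose the identification $X\setminus\{p\}\cong\mathcal C_\Gamma$ with a dilation so that $d(p,\Sigma_\Gamma)=3/2$. Take the maps $\Phi_k$ of Proposition \ref{glue}(a) on a large compact annulus. The hypersurface $\Sigma_\Gamma$ separates the two ends of $X\setminus\{p\}$, so its image separates $p_k$ from the complement of a bounded ball. Hence $\Phi_k$ restricts to a $\delta$-neck for large $k$.

For (b), we may assume that the groups of the two necks $\Psi_k,\Psi_k'$ are fixed. By \eqref{necksize}, Lemma \ref{distortion} and (S1), subsequences converge as charts to conformal embeddings $\Psi,\Psi'$ of $\mathcal C_\Gamma,\mathcal C_{\Gamma'}$ into $X\setminus\{p\}$. Their lifts to universal covers are M\"obius maps sending $\R^n\setminus\{0\}$ into itself. Such maps permute $0$ and $\infty$. Thus $\Psi$ and $\Psi'$ are onto, and $T=\Psi'^{-1}\circ\Psi$ is induced by an orthogonal map, a dilation, and possibly an inversion. In particular $\Gamma=\Gamma'$.

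By Proposition \ref{glue}(b) there is an embedding of $\{1\le|x|\le2\}/\Gamma$ into $M_k\setminus\{p_k\}$ which equals $\Psi_k$ near $|x|=1$ and $\Psi_k'\circ T$ near $|x|=2$. So $\Psi_k|_{\Sigma_\Gamma}$ is isotopic in $M_k\setminus\{p_k\}$ to $\Psi'_k\circ\iota$, where $\iota$ is an isometry of $\Sigma_\Gamma$. Extend this to an ambient isotopy fixing $p_k$. It carries $D(\Psi_k)$ onto $D(\Psi_k')$, so the necks have the same type.
\end{proof}

\subsection{Decomposition into bodies and necks}

\begin{proof}[Proof of Theorem \ref{thm_finite}]
We first prove the statement about limits. Suppose that $M_k\to X$ and that the measures $\mu_k$ converge weakly. At most $\Lambda\eps_0^{-n/2}$ points carry an atom of mass at least $\eps_0^{n/2}$. Near any other point, Theorem \ref{thm_gauge} and Lemma \ref{distortion} give a limit chart.

For finiteness, we show that any sequence $M_k$ has a subsequence of mutually diffeomorphic manifolds. We pass to subsequences without further mention. Fix $\delta\le\delta_1$ with $(1+\delta)^2\le1+\delta_0$, and take $\eps\le\eps_1$ as in Proposition \ref{neck}(a). Choose $\eps_*>0$ so that the chart of Theorem \ref{thm_gauge} has dilatation at most $1+\delta$ when $\mu(B(p,r))\le\eps_*$.

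\emph{Choice of centers.} On $M_k$ consider the positive $1$-Lipschitz function
\[
\rho(x)=\sup\{r\le1:\mu_k(B(x,r))\le\eps_*\}.
\]
Choose points successively, each minimizing $\rho$ among those $x$ for which $B(x,\rho(x))$ is disjoint from the corresponding balls already chosen. Each chosen ball has radius $1$ or energy $\eps_*$. We thus obtain a set $S_k$ of bounded cardinality. For each $x$ there is $p\in S_k$ with $d(x,p)\le\rho(x)+\rho(p)\le2\rho(x)$. Hence
\begin{equation}\label{centers}
\rho(x)\ge\tfrac12d(x,S_k).
\end{equation}
We may assume that the cardinality of $S_k$ is constant, and we label its points.

\emph{Choice of scales.} Consider the numbers $1$ and $\min\rho$, the distances between distinct points of $S_k$, and the dyadic $s\in[\min\rho,1]$ for which some $(p,s)$ with $p\in S_k$ is not $\eps$-good. There are boundedly many such numbers. We may therefore choose sequences $t_k^0,\dots,t_k^m$ with
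\[
t_k^0=1,\qquad t_k^{j+1}/t_k^j\to0,
\]
such that each of these numbers is comparable, uniformly in $k$, to some $t_k^j$, and $\min\rho$ is comparable to $t_k^m$.

There is then $R_0$ such that $(p,s)$ is $\eps$-good for all $p\in S_k$, $1\le j\le m$, and dyadic $s\in[R_0t_k^j,t_k^{j-1}/R_0]$. By Proposition \ref{neck}, there are $\delta$-necks at all these pairs, and for given $p$ and $j$ they have a single type. Call it $\tau_k(p,j)$.

\emph{Induction.} We show by downward induction on $j$ that $\tau_k(p,j)$ may be assumed independent of $k$. Rescale $M_k$ by $1/t_k^j$, and pass to a limit $X$ based at $p$. Let $S\subset X$ be the finite set of limits of points of $S_k$. By \eqref{centers}, Theorem \ref{thm_gauge} and Lemma \ref{distortion}, $X\setminus S$ is covered by limits of charts with dilatation at most $1+\delta$. If $j=m$, this holds on all of $X$.

Fix a large $R$, and choose an outer $\delta$-neck at $p$, at a dyadic scale between $Rt_k^j$ and $2Rt_k^j$. If $j<m$, then for each $q\in S$ choose a point of $S_k$ converging to $q$, and an inner $\delta$-neck there, at a dyadic scale between $t_k^j/R$ and $2t_k^j/R$. If $j=m$ we use no inner necks. By \eqref{necksize}, for large $R$ the domains of the inner necks are disjoint and lie inside that of the outer neck. Let $Y_k$ be the compact region between the outer neck and the inner necks.

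The sets $Y_k$ accumulate on a compact subset of the part of $X$ covered by charts. By \eqref{necksize} and Lemma \ref{distortion}, each neck $\Psi_k$ has a fixed group and converges as a chart. Apply Proposition \ref{glue}(b) with $N_k=M_{k+1}$, taking $G_k=\Psi_{k+1}\circ\Psi_k^{-1}$ near each boundary component. For large $k$ we obtain an embedding of $Y_k$ into $M_{k+1}$ which carries $\partial Y_k$ onto $\partial Y_{k+1}$ and respects the boundary parametrizations. Its image is either $Y_{k+1}$ or the closure of the complement. Since the embeddings converge to the identity, the image is $Y_{k+1}$.

By the induction hypothesis, each inner neck has constant type. The isometry group of $\Sigma_\Gamma$ has finitely many components. After passing to a subsequence and adjusting the maps in a collar, the corresponding inner domains in $M_k$ and $M_{k+1}$ are therefore diffeomorphic by maps which respect the boundary parametrizations exactly. Join these maps to the map $Y_k\to Y_{k+1}$, and smooth along the common boundaries by the uniqueness of collars. This shows that $\tau_k(p,j)=\tau_{k+1}(p,j)$ for large $k$, and completes the induction.

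Finally, apply the same argument with $j=0$ and no outer neck. The limit $X$ is now compact, and we obtain a diffeomorphism $M_k\to M_{k+1}$ for all large $k$.
\end{proof}

\appendix

\section{Global injectivity theorem}\label{app}

We prove the special case of the Zorich--Gromov theorem that was used above.

\begin{proof}[Proof of Proposition \ref{zorich}]
Let $Y$ be the manifold and $f:Y\to S^n$ its developing map. Give $Y$ the pullback of the round metric. Summing functions $1-w_i$, where the $w_i$ are as in the definition of parabolicity for an exhaustion of $Y$, we obtain a smooth proper function $w\ge0$ with $\int_Y|\nabla w|^n<\infty$.

Let $2\le m\le n-1$. By Fubini's theorem, almost every round $m$-sphere $S$ satisfies $\int_{f^{-1}(S)}|\nabla w|^n<\infty$. The same holds for almost every affine $m$-plane in stereographic coordinates. We claim that $f^{-1}(S)$ is complete for such $S$. Suppose that its exponential map at some point is defined on the open ball of radius $t<1$. Then $w\circ\exp$ has gradient in $L^n$ on this ball. As $n>m$, it is bounded. The image of the ball is thus relatively compact, and the exponential map extends to a larger ball. This proves the claim. It follows that $f$ maps each component of $f^{-1}(S)$ diffeomorphically onto $S$.

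Suppose that $f(y_0)=f(y_1)$, and join $y_0$ to $y_1$ by a path. After moving the endpoints simultaneously and perturbing the path, we may assume that its image is a closed polygon in $\R^n$ with generic vertices. Divide this polygon into triangles with a common vertex. Each triangle lies in a $2$-plane of the above kind, so its boundary lifts to a closed loop from every starting point. Hence $y_0=y_1$, and $f$ is injective.

Almost every round hypersphere that meets $f(Y)$ is contained in it. Thus $f(Y)$ is dense, and almost every round hypersphere lies in $f(Y)$. Any finite set of points in the complement can therefore be separated from one another by spheres in $f(Y)$, and these points determine distinct ends. So the complement has at most $j$ points. Since it is finite and $Y$ has $j$ ends, it has exactly $j$ points.
\end{proof}

\end{document}
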